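\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\textsf{Prob}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\bf Bulk universality of $\beta$-ensembles under a Dini condition at a single point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns the eigenvalues of a $\beta$-ensemble with potential $V$ that lie within $O(1/n)$ of a fixed energy $E$. We prove, for every $\beta>0$, that the rescaled eigenvalues converge to the $\Sine$ process whenever the limiting density at $E$ is positive and
$$
\int_0 \sup_{|x-E|\le t}|V'(x)-V'(E)|\,\frac{dt}{t}<\infty .
$$
No smoothness is needed away from $E$, nothing is assumed about the shape of the limiting support, and there is no averaging in $E$. The proof starts from a localized loop equation, which resembles the sum rule of the ladder operator method. As an application, the local processes at different energies are shown to be asymptotically independent.
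\end{abstract}

\section{Introduction}

A central prediction of random matrix theory is that the eigenvalues near a point $E$ of the bulk have a limit law which depends on the Dyson index $\beta$ and not on the potential $V$. For the Gaussian potential this limit is the $\Sine$ process of Valk\'o and Vir\'ag \cite{VV}. When $\beta=2$, orthogonal polynomials are available, and the prediction is known for analytic potentials \cite{DKMVZ} and for potentials with a few derivatives \cite{PS,MM}. Levin and Lubinsky \cite{LL} showed that in this case smoothness matters only near $E$, where one continuous derivative and a positive continuous limiting density suffice; see also the survey \cite{Lub}.

For general $\beta$ much more has been required. Bourgade, Erd\H{o}s and Yau proved universality, averaged over $E$, for analytic potentials \cite{BEY1,BEY2} and then for $C^4$ potentials \cite{BEY3}, always with a one-interval support. Landon, Sosoe and Yau \cite{LSY} removed the averaging for $\beta\ge1$. Shcherbina \cite{Sh} treated analytic potentials with several intervals, and transport maps give related results for smooth potentials \cite{BFG,Bek}. All these theorems need at least four derivatives on the whole support. They also need a regular equilibrium measure, whose density is positive inside finitely many intervals and vanishes like a square root at their ends. To our knowledge it has remained open whether universality for general $\beta$ is a local property of $V$, and even whether it holds for convex $C^2$ potentials.

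We settle both questions. Suppose that the empirical measure converges, that its limit has density $\rho>0$ at $E$, and that $V'$ satisfies a Dini condition at the single point $E$. Theorem \ref{thm1} states that, for every $\beta>0$,
\begin{equation}\label{main}
\sum_{j=1}^n\delta_{\,n\rho(x_j-E)}\ \Longrightarrow\ \Sine ,
\end{equation}
together with all correlation functions. This covers every potential of class $C^{1,\alpha}$ near $E$, for any $\alpha>0$, however singular the equilibrium measure may be elsewhere. It also covers almost every bulk energy of an arbitrary convex potential. A uniform Lipschitz bound on the potentials is not enough, as an example at the end of section \ref{sec:univ} shows. For $\beta=2$ we claim no improvement on \cite{LL}.

Our first step has a parallel in the ladder operator method \cite{CI}, in the form used by Basor, Chen and Zhang \cite{BCZ}. They restrict the weight to an interval, obtain an exact finite $n$ equation from a summation identity, and then scale that equation. The identity involves the potential only through $V'$ and its divided difference. For general $\beta$ there are no ladder operators, but there is a similar sum rule, the loop equation \cite{Joh}. We localize it near $E$ and find that it closes under the Dini condition alone. Its scaling limit gives a sharp local law; the use of high moments here follows Bourgade, Mody and Pain \cite{BMP}.

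Two further steps identify the limit. First, the local law of the eigenvalues is almost invariant under translations. This is a Mermin--Wagner argument in the manner of Fr\"ohlich and Pfister \cite{FP}, which Lebl\'e \cite{Leb} has used for the planar Coulomb gas. Second, we freeze all eigenvalues outside an interval and compare the rest with one fixed log-concave ensemble. Conditioning of this kind appears in \cite{BEY1,DHLM}. Convexity in the gaps underlies \cite{BEY1} and the uniqueness theorem of Erbar, Huesmann and Lebl\'e \cite{EHL}, and we turn it into concentration by Maurey's argument \cite{Mau}. Bourgade and Huang \cite{BH} have recently characterized $\Sine$, for rational $\beta$, by its hierarchy of loop equations. Neither of these uniqueness theorems is used below.

In \cite{BCZ} the scaled equation is applied to the asymptotic independence of the two extreme eigenvalues. Our argument has a bulk application of the same kind. Theorem \ref{thm2} states that the process in \eqref{main} is asymptotically independent of all eigenvalues at distance $\gg1/n$ from $E$.

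Section \ref{sec:pre} fixes the hypotheses and collects three lemmas. Section \ref{sec:st} derives the sum rule and scales it. Section \ref{sec:loc} studies the local process and ends with the proofs of universality and of asymptotic independence.

\section{Preliminaries}\label{sec:pre}

Fix $\beta>0$. For each $n$, let $V_n:\R\to(-\infty,+\infty]$ be a Borel function for which
\begin{equation}\label{jpdf}
\frac1{Z_n}\prod_{i<j}|x_i-x_j|^\beta\prod_{k=1}^n e^{-\beta nV_n(x_k)/2}
\end{equation}
is a probability density on $\R^n$, with a suitable constant $Z_n$. Put $L_n:=\frac1n\sum_j\delta_{x_j}$ and fix $E\in\R$. We make the following assumptions.

\begin{itemize}
\item[(C1)] $L_n$ converges weakly, in probability, to a non-random probability measure $\sigma$.
\item[(C2)] There are $\delta_0>0$, real numbers $v_n\to v$, and a nondecreasing function $\omega:(0,\infty)\to[0,\infty)$ with $\int_0^1\omega(t)\,dt/t<\infty$, such that $V_n$ is Lipschitz on $[E-2\delta_0,E+2\delta_0]$ and
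$$|V_n'(x)-v_n|\le\omega(|x-E|)\qquad\text{for almost every $x$ in this interval.}$$
\item[(C3)] The density of $\sigma$ at $E$ is positive:
\begin{equation}\label{rho}
\rho:=\lim_{\eta\downarrow0}\frac1\pi\int\frac{\eta\,d\sigma(x)}{(x-E)^2+\eta^2}>0 .
\end{equation}
\end{itemize}
We show in lemma \ref{lem:ll} that the limit in \eqref{rho} exists and is finite under (C1) and (C2). The local process is
$$
\xi_n:=\sum_j\delta_{y_j},\qquad y_j:=n\rho(x_j-E).
$$

Suppose that $V_n=V$ is continuous and $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. Then (C1) holds, and $\sigma$ is the equilibrium measure \cite[Theorem 2.6.1]{AGZ}. Condition (C2) holds if $V'$ is H\"older continuous near $E$. In that case it also holds for $V_n(x)=V(x+E_n-E)$, so energies $E_n\to E$ are included. If $V$ is convex, then $V'$ is differentiable almost everywhere, and (C2) holds for almost every $E$ with $\omega(t)=Ct$.

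We use two published results. Throughout, $\Sine$ is normalized to unit intensity, and convergence of point processes refers to the vague topology.

\begin{lemma}[{\cite[Theorem 1]{VV}}]\label{lem:vv}
For $V_n(x)=x^2/2$ and $E=0$, so that $\rho=1/\pi$, the process $\xi_n$ converges in law to $\Sine$.
\end{lemma}

\begin{lemma}[Pr\'ekopa--Leindler, see \cite{Gar}]\label{lem:pl}
Let $f_0,f_1,f_2\ge0$ be integrable on $\R^K$, with $f_2(\frac{t+t'}2)^2\ge f_0(t)f_1(t')$ for all $t,t'$. Then $(\int f_2)^2\ge\int f_0\int f_1$.
\end{lemma}

To explain the third lemma, take $\beta=2$ and a smooth weight $e^{-\mathsf v}$, where $\mathsf v=nV$. Let $P_j$ be the monic orthogonal polynomials, with squared norms $h_j$. They satisfy the lowering relation $P_n'=-B_nP_n+(h_n/h_{n-1})A_nP_{n-1}$, where $A_j(z)$ is the mean of $(\mathsf v'(z)-\mathsf v'(x))/(z-x)$ against $P_j^2e^{-\mathsf v}/h_j$. After completing the square, the summation identity $(S_2')$ of \cite{BCZ} reads
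\begin{equation}\label{S2}
\Big(B_n+\frac{\mathsf v'}2\Big)^2-\frac{h_n}{h_{n-1}}A_nA_{n-1}
=\frac{\mathsf v'(z)^2}{4}-\E\sum_{k=1}^n\frac{\mathsf v'(z)-\mathsf v'(x_k)}{z-x_k}.
\end{equation}
The left side governs the local frequency of $P_n$. The right side makes sense for every $\beta$, and it stays under control at $z=E$ if $V'$ is Dini there. We shall recover it from the following integration by parts formula.

\begin{lemma}\label{lem:ibp}
Let $\phi\in C^1(\R)$ be supported in $[E-2\delta_0,E+2\delta_0]$, and let $F\in C^1(\R^n)$ be bounded with bounded gradient. Both may be complex valued. Then
\begin{multline*}
\E\Big[F\Big(\iint\frac{\phi(x)-\phi(y)}{x-y}\,dL_n\,dL_n-\int V_n'\phi\,dL_n+\frac{2/\beta-1}{n}\int\phi'\,dL_n\Big)\Big]\\
+\frac2{\beta n^2}\,\E\sum_j\phi(x_j)\,\partial_jF=0 .
\end{multline*}
\end{lemma}

\begin{proof}
By linearity we may take $\phi$ real. In the integral defining $\E F$, substitute $x_j\mapsto x_j+t\phi(x_j)$ for all $j$, with $t$ small. The ratio of the new density, including its Jacobian, to the old one is Lipschitz in $t$, uniformly in $(x_j)$. It is differentiable at $t=0$ for almost every $(x_j)$. Differentiating at $t=0$ and dividing by $\beta n^2/2$ gives the formula.
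\end{proof}

From now on $E=0$. We write $\|X\|_p=(\E|X|^p)^{1/p}$, where $p$ is an even integer. The positive constants $C,c$ may depend on $\beta$, $p$, the data in (C1)--(C3) and a fixed test function. They do not depend on $n$, on the spectral variable, or on the parameters $\delta,K,R$ introduced below.

\section{Studies of the Stieltjes transform}\label{sec:st}

This section proves a local law for
$$
u_n(z):=\int\frac{dL_n(x)}{z-x}-\frac{v_n}2,\qquad \eta:=\im z>0 .
$$
We shall often use that $\im u_n<0$ and
\begin{equation}\label{im}
\int\frac{dL_n(x)}{|z-x|^2}=\frac{|\im u_n(z)|}{\eta},\qquad L_n([-t,t])\le2t\,|u_n(it)| .
\end{equation}

\subsection{Derivation of the sum rule}

Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $0<\delta\le\delta_0$ and $|z|\le\delta/2$, set
$$
\phi(x):=\frac{\chi(x/\delta)}{z-x},\qquad \psi(x):=\frac{1-\chi(x/\delta)}{z-x}.
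$$
For a probability measure $\nu$ and a real number $a$, define
$$
\Lambda_\delta(z,\nu,a):=a\int\psi\,d\nu-\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\nu(x)\,d\nu(y)-\frac{a^2}4 .
$$
The function $\psi$ vanishes on $[-\delta,\delta]$. Hence, for fixed $\delta$ and bounded $a$, $\Lambda_\delta$ is bounded and jointly continuous in $(z,\nu,a)$, with the weak topology for $\nu$. It is real at $z=0$. Put $\Lambda_n:=\Lambda_\delta(z,L_n,v_n)$ and
$$
D_n(z):=\int\chi(x/\delta)\,\frac{V_n'(x)-v_n}{x-z}\,dL_n(x).
$$
The divided difference of $\phi+\psi$ is $1/((z-x)(z-y))$. It follows that
\begin{equation}\label{square}
\iint\frac{\phi(x)-\phi(y)}{x-y}\,dL_n\,dL_n-\int V_n'\phi\,dL_n=u_n(z)^2+\Lambda_n+D_n(z).
\end{equation}
Thus $-\Lambda_n-D_n$ is the localized form of the right side of \eqref{S2}, and $u_n^2$ takes the place of the left side.

\begin{lemma}\label{lem:sum}
For $|z|\le\delta/2$, $\eta>0$ and every constant $\gamma\in\mathbb C$,
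\begin{equation}\label{sumrule}
\|u_n(z)^2+\gamma\|_p\le\|\Lambda_n+D_n(z)-\gamma\|_p+\frac{C}{n\eta}\,\|u_n(z)\|_p .
\end{equation}
\end{lemma}

\begin{proof}
Let $P=u_n(z)^2+\gamma$, and apply lemma \ref{lem:ibp} with $F=|P|^{p-2}\overline P$. We have
$$
|\phi|\le\frac1\eta,\qquad|\phi'(x)|\le\frac{C}{|z-x|^2},\qquad
|\partial_jF|\le\frac{C|P|^{p-2}|u_n|}{n|z-x_j|^2}.
$$
By \eqref{square} and \eqref{im},
$$
\E|P|^p\le\E\Big[|P|^{p-1}\Big(|\Lambda_n+D_n-\gamma|+\frac{C|u_n|}{n\eta}\Big)\Big]
+C\,\E\Big[|P|^{p-2}\frac{|u_n|^2}{(n\eta)^2}\Big].
$$
H\"older's inequality gives $\|P\|_p^2\le A\|P\|_p+B^2$, where $B=C\|u_n\|_p/(n\eta)$ and $A=\|\Lambda_n+D_n-\gamma\|_p+B$. Hence $\|P\|_p\le A+B$.
\end{proof}

The sum rule is quadratic in $u_n$, whereas $D_n$ is linear in $L_n$. This is why the estimate closes. Write
$$\Omega(\delta):=\int_0^{4\delta}\omega(t)\,\frac{dt}t ,$$
so that $\omega(\delta)\le\Omega(\delta)\to0$ as $\delta\to0$.

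\begin{lemma}\label{lem:apriori}
For $n\ge2/\delta_0$ and $t\ge1/n$,
\begin{equation}\label{apriori}
\|u_n(it)\|_p\le C,\qquad\|L_n([-t,t])\|_p\le Ct .
\end{equation}
Moreover, for $n\ge2/\delta$, $|z|\le\delta/2$ and $\tau:=\max(2|z|,1/n)$,
\begin{equation}\label{Dbound}
\|D_n(z)\|_p\le C\Big(\Omega(\delta)+\omega(\tau)\frac\tau\eta\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $M:=\sup_{t\ge1/n}\|u_n(it)\|_{2p}$, which is finite for each $n$. By \eqref{im}, $\|L_n([-t,t])\|_p\le2Mt$ for $t\ge1/n$.

The part of $D_n$ coming from $|x|\le\tau$ has norm at most $2M\omega(\tau)\tau/\eta$. For $|x|>\tau$ we have $|x-z|\ge|x|/2$. Cover this region by the shells $t/2<|x|\le t$ with $t=2^{1-j}\delta>\tau$, $j\ge0$. Each shell contributes a norm of at most $8M\omega(t)$, and the sum of these $\omega(t)$ is at most $C\Omega(\delta)$. This proves \eqref{Dbound} with $CM$ in place of $C$.

Now use \eqref{sumrule} with $\delta=\delta_0$, $\gamma=0$ and $z=it$, where $1/n\le t\le\delta_0/2$. It gives
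$$\|u_n(it)\|_{2p}^2=\|u_n(it)^2\|_p\le C+CM .$$
For $t>\delta_0/2$ we have $|u_n(it)|\le C$ directly. Therefore $M^2\le C+CM$, and $M\le C$.
\end{proof}

\subsection{Scaling of the sum rule}

When $\rho>0$, we pass to the local variable and set
$$
S_n(\zeta):=\frac1\rho\,u_n\Big(\frac\zeta{n\rho}\Big)=\sum_j\frac1{\zeta-y_j}-a_n,\qquad a_n:=\frac{v_n}{2\rho}.
$$
For $\zeta$ in a compact subset of the upper half plane, $|S_n(\zeta)-S_n(i\rho)|$ is bounded by a constant times $|\im S_n(i\rho)|$. Hence, by \eqref{apriori},
\begin{equation}\label{locbd}
\|S_n(\zeta)\|_p\ \text{ is bounded, uniformly in $n\ge2/\delta_0$ and locally uniformly in $\zeta$.}
\end{equation}

\begin{lemma}\label{lem:ll}
Under {\rm(C1)} and {\rm(C2)}, the limit $\rho$ in \eqref{rho} exists and is finite. If $\rho>0$, then
\begin{equation}\label{ll}
\limsup_{n\to\infty}\|S_n(\zeta)+i\pi\|_p\le\frac C{\im\zeta}\qquad\text{for }\im\zeta\ge1 .
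\end{equation}
\end{lemma}

\begin{proof}
Let $u(z)=\int(z-x)^{-1}d\sigma(x)-v/2$. Fix $0<\eta\le\delta/2$. Let $n\to\infty$ in \eqref{sumrule}, with $z=i\eta$ and $\gamma=\Lambda_\delta(i\eta,\sigma,v)$. By (C1), bounded convergence and \eqref{Dbound},
$$|u(i\eta)^2+\Lambda_\delta(i\eta,\sigma,v)|\le C\Omega(\delta).$$
The real numbers $\gamma_\delta:=\Lambda_\delta(0,\sigma,v)$ therefore satisfy
$$\limsup_{\eta\downarrow0}|u(i\eta)^2+\gamma_\delta|\le C\Omega(\delta).$$
It follows that $\gamma_\delta$ tends to a real limit $\gamma_0$ as $\delta\to0$, and that $u(i\eta)^2\to-\gamma_0$ as $\eta\downarrow0$. Since $\im u<0$, the limit in \eqref{rho} exists and equals $\pi^{-1}\sqrt{\max(\gamma_0,0)}$.

Suppose that $\rho>0$, so that $\gamma_0=\pi^2\rho^2$. Apply \eqref{sumrule} with $z=\zeta/(n\rho)$ and $\gamma=\gamma_0$. In \eqref{Dbound} the ratio $\tau/\eta$ is then independent of $n$, and $\omega(\tau)\to0$. Thus
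$$\limsup_n\|\Lambda_n+D_n-\gamma_0\|_p\le|\gamma_\delta-\gamma_0|+C\Omega(\delta).$$
Let $X=\limsup_n\|S_n(\zeta)\|_p$, which is finite by \eqref{locbd}. Sending $\delta\to0$, we obtain
$$
\limsup_n\|S_n(\zeta)^2+\pi^2\|_p\le\frac{CX}{\im\zeta}.
$$
For $\im\zeta\ge1$ this implies $X^2\le\pi^2+CX$, so $X\le C$. Finally $|S_n-i\pi|\ge\pi$, because $\im S_n<0$. This gives \eqref{ll}.
\end{proof}

We assume (C3) from here on.

\subsection{The counting function}

Let $N(t)=\xi_n((0,t])$ for $t\ge0$, and $N(t)=-\xi_n((t,0])$ for $t<0$. For a large integer $K$, put
$$\kappa:=K^{1/10},$$
and let $\mathcal G$ be the event on which
\begin{equation}\label{good}
\sup_{|t|\le K^3}|N(t)-t|\le\kappa,\qquad|\re S_n(iK)|\le\frac\kappa K,\qquad|S_n(iK^3)|\le\kappa .
\end{equation}

\begin{lemma}\label{lem:good}
We have $\lim_{K\to\infty}\limsup_{n\to\infty}\Prob(\mathcal G^c)=0$.
\end{lemma}

\begin{proof}
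The last two conditions in \eqref{good} follow from \eqref{ll} and Markov's inequality.

For the first, fix $t$. Almost surely no $y_j$ equals $0$ or $t$. Let $\Gamma$ be the path that rises from $0$ to height $|t|+1$, runs horizontally, and descends to $t$. Then
$$
\pi(N(t)-t)=-\im\int_\Gamma(S_n(\zeta)+i\pi)\,d\zeta .
$$
We have $|\arctan(1/d)-d/(1+d^2)|\le C/(1+d^2)$ for real $d\ne0$. Hence, for $x\in\{0,t\}$,
$$
\Big|\int_0^1\re S_n(x+i\eta)\,d\eta-\re S_n(x+i)\Big|\le C|\im S_n(x+i)| .
$$
So the parts of $\Gamma$ below height $1$ contribute at most $C|S_n(i)|+C|S_n(t+i)|$. On the rest of $\Gamma$ we use Minkowski's inequality and \eqref{ll}; the bound \eqref{locbd} allows the $\limsup$ to be taken inside the integral. The result is
$$\limsup_n\|N(t)-t\|_p\le C\log(2+|t|).$$

Since $N$ is monotone, it is enough to have $|N(t)-t|\le\kappa-1$ at the integers $|t|\le K^3$. Take $p=40$. In the limit, a union bound gives a failure probability of at most $CK^3(\log K)^{40}/K^4$, which tends to $0$.
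\end{proof}

\section{Studies of the local process}\label{sec:loc}

Fix a nonnegative $f\in C^1(\R)$ supported in $[-r,r]$, and define
$$
F_s:=\exp\Big(-\sum_jf(y_j-s)\Big),\qquad\overline F:=\frac1K\int_0^KF_s\,ds .
$$
We first show that $F_0$ may be replaced by $\overline F$ inside expectations. We then show that $\overline F$ is close to a number which does not depend on the potential.

In the variables $y_j$, the one-body weight in \eqref{jpdf} is proportional to $e^{-\beta(a_ny+e_n(y))}$, where
$$e_n(y):=\frac n2\Big(V_n\Big(\frac y{n\rho}\Big)-V_n(0)\Big)-a_ny .$$
By (C2), $|e_n(y)|\le|y|\,\omega(|y|/(n\rho))/(2\rho)$ on any bounded set, once $n$ is large. Thus
\begin{equation}\label{flat}
e_n\to0\quad\text{locally uniformly.}
\end{equation}

\subsection{Translations}

Call a sequence of random variables $Y_n$ \emph{remote} if $|Y_n|\le1$ and, for some $R_n\to\infty$, each $Y_n$ is a function of the restriction of $\xi_n$ to $\{|y|>R_n\}$.

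\begin{lemma}\label{lem:tr}
For every $K$ and every remote sequence,
$$\lim_{n\to\infty}\E\big[(\overline F-F_0)Y_n\big]=0 .$$
\end{lemma}

\begin{proof}
Let $R\ge2K+r+3$. Let $\varphi(y)$ equal $1$ for $|y|\le R$, equal $2-\log|y|/\log R$ for $R\le|y|\le R^2$, and equal $0$ for $|y|\ge R^2$. For $0\le s\le K$, the maps $T_\pm(y)=y\pm s\varphi(y)$ are increasing bi-Lipschitz bijections of $\R$. They are the identity outside $[-R^2,R^2]$.

Let $\mathsf p$ be the density of $(y_1,\dots,y_n)$. Then
$$\mathsf p_\pm(y_1,\dots,y_n):=\mathsf p(T_\pm y_1,\dots,T_\pm y_n)\prod_jT_\pm'(y_j)$$
are probability densities too. Put $q_{ij}=(\varphi(y_i)-\varphi(y_j))/(y_i-y_j)$ and $q_{jj}=\varphi'(y_j)$, so that $|sq_{ij}|\le1/2$. The linear part of the potential cancels in the product $\mathsf p_+\mathsf p_-$, and we find
\begin{multline}\label{second}
\log\frac{\mathsf p^2}{\mathsf p_+\mathsf p_-}=-\beta\sum_{i<j}\log(1-s^2q_{ij}^2)-\sum_j\log(1-s^2q_{jj}^2)\\
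+\beta\sum_{|y_j|\le R^2}\big(e_n(T_+y_j)+e_n(T_-y_j)-2e_n(y_j)\big).
\end{multline}
The expectation of the last sum tends to $0$, uniformly in $s$, by \eqref{flat} and \eqref{apriori}. The other two terms add up to at most $CK^2\sum_{i,j}q_{ij}^2$.

Let $I_0=[-R,R]$ and $I_k=\{2^{k-1}R<|y|\le2^kR\}$ for $k\ge1$. If $y_i\in I_k$ and $y_j\in I_l$ with $k\le l$, then
$$|q_{ij}|\le\frac{C(1+l-k)}{2^lR\log R},$$
and $q_{ij}=0$ when $k\ge1+\log_2R$. By \eqref{apriori}, $\E[\xi_n(I_k)\xi_n(I_l)]\le C2^{k+l}R^2$. Therefore
$$
\E\sum_{i,j}q_{ij}^2\le\frac C{\log^2R}\sum_{k<1+\log_2R}\ \sum_{l\ge k}(1+l-k)^22^{k-l}\le\frac C{\log R}.
$$

The expectation of \eqref{second} is the sum of the relative entropies of $\mathsf p$ with respect to $\mathsf p_+$ and $\mathsf p_-$. Both are nonnegative. Pinsker's inequality now gives
$$\limsup_n\ \sup_{0\le s\le K}\int|\mathsf p-\mathsf p_-|\le\frac{CK}{\sqrt{\log R}}.$$
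Once $R_n\ge R^2$, applying $T_-$ to every point turns $F_0Y_n$ into $F_sY_n$. Thus $\E[F_0Y_n]=\int F_sY_n\,\mathsf p_-$, and $|\E[(F_s-F_0)Y_n]|\le\int|\mathsf p-\mathsf p_-|$. Average over $s$, let $n\to\infty$, and then let $R\to\infty$.
\end{proof}

\subsection{The ensemble between two end points}

We introduce a reference ensemble which depends only on $K$ and $\beta$. Let $\ell:=K+1$ and
\begin{gather*}
\mathcal Q:=\{\mathbf t:\ 0<t_1<\dots<t_K<\ell,\ \ |t_i-i|\le2\kappa\text{ for all }i\},\\
\Phi_0(t):=-t\log t-(\ell-t)\log(\ell-t).
\end{gather*}
The set $\mathcal Q$ is convex. The function $\Phi_0$ is concave on $(0,\ell)$, with oscillation $\ell\log2$. Let $\mu_K$ be the probability measure on $\mathcal Q$ with density $\mathsf m$ proportional to
$$\prod_{i<j}(t_j-t_i)^\beta\prod_ie^{\beta\Phi_0(t_i)} .$$
Define
$$
\mathcal Q^\circ:=\{\mathbf t\in\mathcal Q:\ t_1\ge K^{-2},\ t_K\le\ell-K^{-2}\},\qquad
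H(\mathbf t):=\int_\R\big(1-e^{-\sum_if(t_i-s)}\big)\,ds ,
$$
and let $\mathsf h_K$ be a median of $H$ under $\mu_K$.

The function $H$ is translation invariant, so it depends only on the gaps $g_i=t_{i+1}-t_i$, and
$$\frac{\partial H}{\partial g_i}=\int e^{-\sum_jf(t_j-s)}\sum_{j>i}f'(t_j-s)\,ds .$$
The integrand vanishes for $s<t_{i+1}-r$. For $s>t_{i+1}+r$ it is the $s$-derivative of the exponential, so that range contributes at most $1$. In the remaining range it is at most $C\kappa$, provided $|t_j-j|\le2\kappa$ for all $j$. Hence any two increasing configurations with this property satisfy
\begin{equation}\label{lip}
|H(\mathbf t)-H(\mathbf t')|\le C\kappa\sum_{i<K}|g_i-g_i'| .
\end{equation}

\begin{lemma}\label{lem:ref}
For large $K$,
$$\mu_K(\mathcal Q^\circ)\ge c,\qquad\mu_K\big(|H-\mathsf h_K|\ge K/\kappa\big)\le4e^{-c\sqrt K}.$$
\end{lemma}

\begin{proof}
With $\epsilon=K^{-2}$, the map $t_i\mapsto(1-\epsilon)t_i+\epsilon i$ sends $\mathcal Q$ into $\mathcal Q^\circ$. Its Jacobian is $(1-\epsilon)^K$. It multiplies each difference $t_j-t_i$ by at least $1-\epsilon$. By concavity it lowers each $\Phi_0(t_i)$ by at most $\epsilon\ell\log2$. So it multiplies $\mathsf m$ by at least a constant, which proves the first bound.

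For $\mathbf t,\mathbf t'\in\mathcal Q$, put
$$\mathcal D(\mathbf t,\mathbf t'):=\sum_{i<K}\Big(\frac{g_i-g_i'}{g_i+g_i'}\Big)^2\le\sum_{i<K}\log\frac{(g_i+g_i')^2}{4g_ig_i'} .$$
Every factor of $\mathsf m$ is log-concave. Keeping the gain from the factors with $j=i+1$, we get
$$\mathsf m\Big(\frac{\mathbf t+\mathbf t'}2\Big)^2\ge e^{\beta\mathcal D(\mathbf t,\mathbf t')}\,\mathsf m(\mathbf t)\,\mathsf m(\mathbf t').$$
Apply lemma \ref{lem:pl} to $\mathsf m1_A$, $\mathsf m1_B$ and a multiple of $\mathsf m$. For Borel sets $A,B\subset\mathcal Q$ this gives
\begin{equation}\label{AB}
\mu_K(A)\,\mu_K(B)\le\exp\Big(-\beta\inf_{A\times B}\mathcal D\Big).
\end{equation}

On $\mathcal Q$ each gap is at most $1+4\kappa$, and the gaps add up to at most $\ell$. So $\sum(g_i+g_i')^2\le C\kappa K$. By \eqref{lip} and the Cauchy--Schwarz inequality,
$$|H(\mathbf t)-H(\mathbf t')|^2\le C\kappa^3K\,\mathcal D(\mathbf t,\mathbf t').$$
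Take $A=\{H\le\mathsf h_K\}$ and $B=\{H\ge\mathsf h_K+K/\kappa\}$. On $A\times B$ we have $\mathcal D\ge cK/\kappa^5=c\sqrt K$. Since $\mu_K(A)\ge1/2$, \eqref{AB} gives $\mu_K(B)\le2e^{-c\sqrt K}$. The lower tail is treated in the same way.
\end{proof}

We now compare the true eigenvalues with $\mu_K$. Put $m_K:=1-\mathsf h_K/K$. This number depends only on $K$, $\beta$ and $f$.

\begin{lemma}\label{lem:avg}
We have $\lim_{K\to\infty}\limsup_{n\to\infty}\E|\overline F-m_K|=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: conditioning.} Work on the event that $\xi_n$ has at least $\ell$ positive points. Relabel the points so that the first $\ell$ positive ones are $y_1<\dots<y_K<y_\ell=:b$. Put $\lambda=b/\ell$ and $t_i=y_i/\lambda$. On $\mathcal G$ these points exist, and
\begin{equation}\label{rigid}
|y_i-i|\le\kappa\quad(1\le i\le\ell),\qquad|\lambda-1|\le\kappa/\ell,\qquad\mathbf t\in\mathcal Q .
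\end{equation}

Let $\mathcal F$ be generated by the points outside $(0,b)$, including $b$ itself. Define the concave function
$$\Phi(y):=\sum_{y_j\notin(0,b)}\log|y-y_j|-a_ny,\qquad0<y<b,$$
and set $\Psi(t):=\Phi(\lambda t)-\Phi_0(t)$. Split the ordered form of \eqref{jpdf} according to the number of negative points. This shows that, given $\mathcal F$, the vector $\mathbf t$ has a density on $0<t_1<\dots<t_K<\ell$ proportional to
\begin{equation}\label{cond}
\prod_{i<j}(t_j-t_i)^\beta\prod_i\exp\big[\beta\big(\Phi_0(t_i)+\Psi(t_i)-e_n(\lambda t_i)\big)\big].
\end{equation}

\emph{Step 2: the field of the frozen points.} Let $d(t)=\min(t,\ell-t)$. We claim that there is a constant $C_1$ such that, on $\mathcal G$,
\begin{equation}\label{field}
|\Psi'(t)|\le\frac{C_1\kappa}{d(t)},\qquad0<t<\ell .
\end{equation}
For $0<y<b$ we have
$$\Phi'(y)=\re S_n(iK)+\int k\,d\xi_n,\qquad k(s):=\frac{1_{\{s\notin(0,b)\}}}{y-s}+\frac s{K^2+s^2},$$
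and a direct integration gives $\int_\R k(s)\,ds=\log((b-y)/y)$.

For $|s|>K^3$ we have $|k(s)|\le CK/s^2$. By the third condition in \eqref{good}, this region contributes at most $C\kappa/K^2$ to both $\int k\,d\xi_n$ and $\int k\,ds$. The supremum and the total variation of $k$ are at most $C/\min(y,b-y)$. By the first condition in \eqref{good} and integration by parts, the two integrals over $|s|\le K^3$ differ by at most $C\kappa/\min(y,b-y)$. With the second condition we obtain
$$\Big|\Phi'(y)-\log\frac{b-y}y\Big|\le\frac{C\kappa}{\min(y,b-y)} .$$
Now $\Phi_0'(t)=\log((\ell-t)/t)$ and $|\Phi_0'(t)|\le\ell/d(t)$. Setting $y=\lambda t$ and using \eqref{rigid} proves \eqref{field}.

Let $\mathcal O$ be the event that $|b-\ell|\le\kappa$ and \eqref{field} holds. Then $\mathcal O\in\mathcal F$ and $\mathcal G\subset\mathcal O$.

\emph{Step 3: comparison of densities.} Work on $\mathcal O$, and let $\mathbf t\in\mathcal Q$. If $d(i)\ge4\kappa$, then \eqref{field} gives
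$$|\Psi(t_i)-\Psi(i)|\le C\kappa^2/d(i).$$
There are at most $8\kappa$ other indices. For these, \eqref{field} gives $|\Psi(t_i)-\Psi(i)|\le C\kappa\log K$ whenever $d(t_i)\ge K^{-2}$.

The upper bound on $\Psi(t_i)-\Psi(i)$ holds without this restriction. Indeed, for $0<t\le1$ the concavity of $\Phi$ gives
$$\Phi(\lambda t)\le\Phi(\lambda)+|\Psi'(1)|+|\Phi_0'(1)|,$$
while $|\Phi_0(t)-\Phi_0(1)|\le C\log K$. So $\Psi(t)\le\Psi(1)+C\kappa$. The same argument applies near $\ell$.

Summing over $i$, we find that $\sum_i(\Psi(t_i)-\Psi(i))$ is at most $C\kappa^2\log K$ on $\mathcal Q$, and at least $-C\kappa^2\log K$ on $\mathcal Q^\circ$. By \eqref{flat}, $|e_n|\le1/K$ on $[0,2K]$ for large $n$. The normalizing integral of \eqref{cond} is at least its integral over $\mathcal Q^\circ$. Hence, on $\mathcal O$ and for every Borel set $B\subset\mathcal Q$,
$$
\Prob(\mathbf t\in B\mid\mathcal F)\le e^{C\kappa^2\log K}\,\frac{\mu_K(B)}{\mu_K(\mathcal Q^\circ)} .
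$$
Since $\kappa^2\log K=o(\sqrt K)$, lemma \ref{lem:ref} yields, for large $K$,
\begin{equation}\label{conc}
\limsup_n\Prob\big(\mathcal G\cap\{|H(\mathbf t)-\mathsf h_K|\ge K/\kappa\}\big)\le e^{-c\sqrt K}.
\end{equation}

\emph{Step 4: return to $\overline F$.} For $r\le s\le b-r$, only $y_1,\dots,y_K$ contribute to $F_s$. The integrand of $H(y_1,\dots,y_K)$ lies in $[0,1]$ and vanishes outside $[-r,b+r]$. So on $\mathcal G$,
$$|K(1-\overline F)-H(y_1,\dots,y_K)|\le C\kappa .$$
By \eqref{lip} and \eqref{rigid}, $|H(y_1,\dots,y_K)-H(\mathbf t)|\le C\kappa^2$. Therefore $|\overline F-m_K|\le C/\kappa$ on $\mathcal G$, except on the event in \eqref{conc}. Both $\overline F$ and $m_K$ are bounded, so lemma \ref{lem:good} completes the proof.
\end{proof}

\subsection{Derivation of universality}\label{sec:univ}

Lemmas \ref{lem:tr} and \ref{lem:avg} show that every remote sequence satisfies
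\begin{equation}\label{key}
\lim_{K\to\infty}\limsup_{n\to\infty}\big|\E[F_0Y_n]-m_K\,\E Y_n\big|=0 .
\end{equation}
This brings us to the main result.

\begin{theorem}\label{thm1}
Let $\beta>0$ and assume {\rm(C1)--(C3)}. Then $\xi_n=\sum_j\delta_{n\rho(x_j-E)}$ converges in law to $\Sine$. Moreover, for every $k\ge1$ and every continuous compactly supported $O:\R^k\to\R$,
$$
\E\sum_{j_1,\dots,j_k\ {\rm distinct}}O(y_{j_1},\dots,y_{j_k})
$$
converges to the corresponding expectation for $\Sine$.
\end{theorem}

\begin{proof}
Take $Y_n=1$ in \eqref{key}. It follows that $(m_K)$ is a Cauchy sequence, and that $\E F_0$ converges to its limit $m$ as $n\to\infty$. The number $m$ depends only on $\beta$ and $f$.

The Gaussian potential satisfies (C1)--(C3) at $E=0$. By lemma \ref{lem:vv}, $m$ is therefore the value of $\E\exp(-\int f\,d\xi)$ for $\xi=\Sine$.

By \eqref{apriori}, all moments of $\xi_n([-T,T])$ are bounded in $n$, for each $T$. The convergence of Laplace functionals thus extends from $C^1$ functions to all continuous $f\ge0$ of compact support. This is equivalent to convergence in law \cite[Theorem 4.11]{Kal}.

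The sum in the second assertion is a continuous function of $\xi_n$, bounded by $C\xi_n([-T,T])^k$ for some $T$. It is uniformly integrable, so its expectation converges.
\end{proof}

Condition (C2) cannot be replaced by a uniform bound on $V_n'$ near $E$. Take $V_n(x)=x^2/2+f(nx)/n$ with $f\not\equiv0$ as above. The ensemble is the Gaussian one reweighted by $\exp(-\frac\beta2\sum_jf(\pi y_j))$. This factor is at most $1$, and its mean has a positive limit, so (C1) and (C3) hold with $\rho=1/\pi$. By lemma \ref{lem:vv}, however, $\xi_n$ converges to $\Sine$ reweighted by the same non-constant factor, which is a different law.

\subsection{Asymptotic independence of the local processes}

Formula \eqref{key} contains more than theorem \ref{thm1}, because the remote sequence is arbitrary.

\begin{theorem}\label{thm2}
Let $\beta>0$ and assume {\rm(C1)--(C3)}. Let $R_n\to\infty$, and let $Y_n$ be a function of the eigenvalues with $|x_j-E|>R_n/n$, with $|Y_n|\le1$. Then, for every nonnegative $f\in C^1(\R)$ of compact support,
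\begin{equation}\label{indep}
\lim_{n\to\infty}\operatorname{Cov}\big(e^{-\int f\,d\xi_n},\,Y_n\big)=0 .
\end{equation}
If {\rm(C2)} and {\rm(C3)} hold at distinct energies $E_1,\dots,E_k$, then the local processes at these energies converge jointly to $k$ independent copies of $\Sine$.
\end{theorem}

\begin{proof}
The sequence $Y_n$ is remote. Since $m_K\to m$ and $\E F_0\to m$, \eqref{indep} follows from \eqref{key}.

Let $\xi_n^{(l)}$ be the local process at $E_l$, and let $f_1,\dots,f_k$ be test functions as above. For large $n$, the product
$$\prod_{l\ge2}\exp\Big(-\int f_l\,d\xi_n^{(l)}\Big)$$
depends only on eigenvalues whose distance from $E_1$ exceeds a fixed positive number. It may therefore serve as $Y_n$ at $E_1$. By \eqref{indep}, theorem \ref{thm1} and induction on $k$, the joint Laplace functional converges to the product of $k$ Laplace functionals of $\Sine$.
\end{proof}

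\end{document}
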